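# Metric geometry of quadratic Siegel disks of high type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which quadratic Siegel disks of high type are quasidisks. The answer is an explicit condition on the tails of the Brjuno sum, and the same condition characterises the John domains. The quasidisks fall into three classes, one of which consists of the chord-arc domains. For Herman numbers of high type we also determine when the Siegel disk is a Hölder domain. The proofs compare the linearisation with a lacunary product built from the changes of coordinates in the near-parabolic renormalisation.

## 1. Introduction

### 1.1. The shape of a Siegel disk

Let $\alpha$ be irrational, and let
$$P_\alpha(z)=e^{2\pi i\alpha}z+z^2 .$$
By the theorems of Siegel, Brjuno and Yoccoz [Yoc95], $P_\alpha$ is linearisable at $0$ exactly when $\alpha$ is a Brjuno number. We then write $\Delta_\alpha$ for its **Siegel disk**.

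When $\alpha$ has bounded type, $\partial\Delta_\alpha$ is a quasicircle through the critical point. This follows from the surgery of Douady and Ghys and the estimates of Herman and Świątek [Dou87, Swi98]. Graczyk and Jones [GJ02] proved that this curve has Hausdorff dimension greater than one. Conversely, if $\partial\Delta_\alpha$ is a quasicircle through the critical point, then $\alpha$ has bounded type; see [Car92, Pet04].

These results do not describe all the quasidisks, because Herman [Her86] found $\alpha$ for which $\partial\Delta_\alpha$ is a quasicircle avoiding the critical point. There are also smooth boundaries [ABC04], boundaries of prescribed regularity [BC07], and Jordan boundaries which avoid the critical point and are not quasicircles [BC03]. All of these examples come from successive perturbations, and the constructions do not reveal which rotation numbers occur. To our knowledge, no arithmetic answer has been available to the basic question: *for which $\alpha$ is $\Delta_\alpha$ a quasidisk?*

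The topology is better understood. Petersen and Zakeri [PZ04] showed that $\partial\Delta_\alpha$ is a Jordan curve for almost every $\alpha$. For Brjuno numbers of high type, Cheraghi [Che25] and Shishikura and Yang [SY] proved that it is always a Jordan curve, and that it contains the critical point exactly when $\alpha$ is a Herman number. More recently, Dudko and Lyubich [DL22] enclosed the post-critical set in a uniform quasidisk for every $\alpha$. This has led to estimates on the conformal radii of the Siegel disks of all renormalisations [Lim26], and to the rigidity of the renormalisation attractor [DLL26]. Those results do not decide whether $\Delta_\alpha$ itself is a quasidisk. We answer the question for rotation numbers of high type.

### 1.2. Statements of the results

Let $\alpha_0=d(\alpha,\mathbb Z)$ and $\alpha_{n+1}=d(1/\alpha_n,\mathbb Z)$, and let $a_n$ be the integer nearest to $1/\alpha_n$. The set $\mathrm{HT}_N$ of numbers of **high type** is defined by $a_n\ge N$ for all $n\geq 0$. Throughout, $N\ge5$ is a fixed integer, large enough for the results of [IS06, Che25] to apply. Put
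$$B_n=\sum_{j\ge n}\alpha_n\cdots\alpha_{j-1}\log\frac1{\alpha_j},\qquad D_n=\alpha_nB_{n+1}.$$
Thus $B_n$ is the Brjuno function at $\alpha_n$, and $D_n$ is what remains of it when the first term is removed.

**Theorem A** (quasidisks). *For a Brjuno number $\alpha\in\mathrm{HT}_N$, the following are equivalent:*

1. *$\Delta_\alpha$ is a quasidisk;*
2. *$\Delta_\alpha$ is a John domain;*
3. *$\inf_n D_n>0$.*

A Jordan curve is **chord-arc** if any two of its points bound a subarc whose length is at most a constant times their distance.

**Theorem B** (three kinds of quasidisks). *Let $\alpha\in\mathrm{HT}_N$ be a Brjuno number with $\inf_nD_n>0$. Exactly one of the following holds.*

1. *$\alpha$ has bounded type. Then $\partial\Delta_\alpha$ contains the critical point and has Hausdorff dimension greater than one.*
2. *$\alpha$ has unbounded type and $\sum e^{-2D_n}=\infty$. Then $\partial\Delta_\alpha$ avoids the critical point and has Hausdorff dimension one, and each of its subarcs has infinite length.*
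3. *$\sum e^{-2D_n}<\infty$. Then $\partial\Delta_\alpha$ avoids the critical point and is a chord-arc curve.*

*In particular, for a Brjuno number $\alpha\in\mathrm{HT}_N$, the curve $\partial\Delta_\alpha$ is chord-arc if and only if $\sum e^{-2D_n}<\infty$.*

The geometry in case (1) is the classical result recalled above. The other cases are easy to realise. Let $\alpha=1/(a_0+1/(a_1+\cdots))$ with $a_0\ge N$.

- If $a_{n+1}=\lceil e^{\sqrt{a_n}}\rceil$, then $D_n\to0$, and $\Delta_\alpha$ is not a John domain.
- If $a_{n+1}=\lceil e^{a_n}\rceil$, then $D_n\to1$, and case (2) holds.
- If $a_{n+1}=\lceil e^{(n+1)a_n}\rceil$, then $D_n=n+1+o(1)$, and case (3) holds.

When the critical point lies on the boundary, a weaker regularity may survive outside bounded type. A **Hölder domain** is the image of $\mathbb D$ under a Hölder continuous conformal map.

**Theorem C** (Hölder domains). *Let $\alpha\in\mathrm{HT}_N$ be a Herman number. Then $\Delta_\alpha$ is a Hölder domain if and only if $\log(a_0a_1\cdots a_n)=O(n)$.*

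For example, $a_n=N+n$ defines a Diophantine number whose Siegel disk is not a Hölder domain. If $a_{2^k}=N+k$ for all $k$, and the other entries equal $N$, then $\Delta_\alpha$ is a Hölder domain but not a John domain.

The high type hypothesis is a real restriction. We expect the three theorems to hold without it, but we do not prove this. On the other hand, the quadratic form of the map is used only to quote the bounded type results. The rest of the argument applies to every map in the Inou–Shishikura class.

### 1.3. Methodology

The strategy is due to Cheraghi [Che23, Che25]. One replaces the changes of coordinates in the renormalisation tower by explicit maps and solves the problem for the explicit system. One then shows that the errors made on different levels do not accumulate. His model is not conformal and records the topology. We use a conformal model, which records the derivative of the linearisation.

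In this model, level $n$ contributes a factor $(1-tw^q)^{-1}$ to the derivative, where $|t|$ is about $e^{-D_n}$. The shape produced by a single factor is familiar from the vector field approximation of a parabolic explosion [BC06]. When $\inf D_n>0$ and $\alpha$ has unbounded type, we show that the Siegel disks recede geometrically fast into the region where the model is accurate. The errors are then summable, and the derivative is uniformly close to a lacunary product. Such products are a classical source of examples in the theory of conformal maps [Pom92], and their geometry can be read off directly.

When $D_n$ is small, the corresponding factor nearly has a pole, and the Siegel disk grows a long narrow finger. Cheraghi's contraction estimate carries this finger up the tower with almost no distortion. This violates the John condition.

## 2. Tails of the Brjuno sum

From now on $\alpha\in\mathrm{HT}_N$ is a Brjuno number. Then $\alpha_n<1/4$ and
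$$B_n=\log(1/\alpha_n)+D_n .$$
We put $\beta_{-1}=1$ and $\beta_n=\alpha_0\cdots\alpha_n$. If $\alpha$ has bounded type, the numbers $D_n$ lie between two positive constants.

Call a level $n$ **resonant** if $\log(1/\alpha_n)\ge B_n/2$. At a resonant level $\alpha_n\le e^{-B_n/2}$, and at any other level $D_n>B_n/2$.

**Lemma 2.1.** *Assume that $\alpha$ has unbounded type and $\delta=\inf D_n>0$. Then $B_{n+1}\ge2B_n$ for all large $n$, and $\log(1/\alpha_n)=o(B_{n+1})$. Moreover, the series*
$$\sum_n\frac1{B_n},\qquad \sum_{n\ \mathrm{resonant}}\alpha_n\log\frac1{\alpha_n},\qquad\sum_{n\ \mathrm{not\ resonant}}e^{-D_n/2}$$
*converge.*

*Proof.* If $n$ is not resonant, then $B_{n+1}=D_n/\alpha_n\ge2B_n$. If $n$ is resonant, then $B_{n+1}\ge\delta e^{B_n/2}$, which exceeds $2B_n$ once $B_n$ passes a threshold depending on $\delta$. Some $B_n$ passes that threshold, because $B_n\ge\log(1/\alpha_n)$. This gives the geometric growth, and hence the convergence of the three series. Finally, $\log(1/\alpha_n)\le\log(B_{n+1}/\delta)$. ∎

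For $n\le m$ define positive integers $q_{n,m}$ as follows. Put $q_{m,m}=1$, and let $q_{n,m}$ be the integer nearest to $q_{n+1,m}/\alpha_n$.

**Lemma 2.2.** *For $n<m$,*
$$\Big|\frac{q_{n+1,m}}{\alpha_n}-q_{n,m}\Big|=\alpha_{n+1}\cdots\alpha_m,\qquad \frac12\le q_{n,m}\,\alpha_n\cdots\alpha_{m-1}\le2 .$$

*Proof.* Suppose that $d(q_{n+1,m}\alpha_{n+1},\mathbb Z)=\alpha_{n+1}\cdots\alpha_m$, which is true for $n+1=m$. As $1/\alpha_n\equiv\pm\alpha_{n+1}$ modulo $1$, the first formula follows. Multiplying it by $\alpha_n$ gives $d(q_{n,m}\alpha_n,\mathbb Z)=\alpha_n\cdots\alpha_m$, so the induction continues downwards. The first formula also shows that $q_{n,m}\alpha_n\cdots\alpha_{m-1}$ changes by at most $16^{n-m}$ when $n+1$ is replaced by $n$. This gives the second formula. ∎

## 3. Metric model for the linearisation

### 3.1. Model products

Write $e(u)=e^{2\pi iu}$, and let $\mathbb H$ be the upper half-plane. Let $\Omega\ni0$ be a Jordan domain. Its **lifted Riemann map** is the conformal map $H:\mathbb H\to e^{-1}(\Omega\setminus\{0\})$ with
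$$H(u+1)=H(u)+1,\qquad H(u)-u\to ib\ \text{ as }\operatorname{Im}u\to\infty,$$
for some real $b$. It extends to a homeomorphism of the closures. By the Koebe distortion theorem there is an absolute constant $C$ with
$$|H(u)-u-ib|+|H'(u)-1|\le Ce^{-2\pi\operatorname{Im}u}\quad\text{for }\operatorname{Im}u\ge1. \tag{3.1}$$

**Definition 3.1.** Let $0<\rho<1$ and $0<\varepsilon<1/2$. A **$(\rho,\varepsilon)$-model product** is a finite (possibly empty) or infinite product
$$\Theta(u)=\prod_k\theta_k(u),\qquad\theta_k(u)=\frac1{1-t_k\,e(Q_ku)},$$
where $|t_k|\le\rho$, and the $Q_k$ are positive integers with $\sum_kQ_k/Q_{k+1}\le\varepsilon$.

With $A=1/(1-\rho)$, the factors satisfy on $\overline{\mathbb H}$
$$\operatorname{Re}\theta_k\ge\tfrac12,\qquad|\theta_k|\le A,\qquad|(\log\theta_k)'|\le2\pi AQ_k,\qquad|\log\theta_k(u)|\le Ae^{-2\pi Q_k\operatorname{Im}u}. \tag{3.2}$$

### 3.2. Geometry of the model

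**Proposition 3.2.** *For every $\rho\in(0,1)$ there is $\varepsilon>0$ with the following property. Let $H$ be the lifted Riemann map of a Jordan domain $\Omega$. Assume that $|H'/\Theta-1|\le\varepsilon$ on $\mathbb H$ for a $(\rho,\varepsilon)$-model product $\Theta$. Then $\partial\Omega$ is a quasicircle of Hausdorff dimension one. It is chord-arc if $\sum|t_k|^2<\infty$, and it has infinite length otherwise.*

*Proof.* Constants depend only on $\rho$ unless stated otherwise. Fix an interval $I=[x,x+s]$ with $0<s\le1$. Call an index $k$ *coarse* if $Q_ks\le\sqrt\varepsilon$, and *fine* if $Q_ks\ge1/\sqrt\varepsilon$. At most one index is neither. Let $\theta$ be the corresponding factor, or $\theta=1$ if there is no such index.

Let $a$ be the product of the coarse factors at $x$. By (3.2), the product of the coarse factors equals $a(1+O(\sqrt\varepsilon))$ throughout the square $I\times(0,s]$.

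*Step 1: the quasicircle property.* At height $\varepsilon^{1/4}s$, the product of the fine factors is close to $1$ when $\varepsilon$ is small, by (3.2). So on the horizontal segment over $I$ at this height, $H'/a$ is close to $\theta$. In particular,
$$\operatorname{Re}(H'/a)\ge1/3,\qquad|H'/a|\le2A .$$

Now let $0<y\le s$. The $i$-th fine index has $Q_ks\ge\varepsilon^{1/2-i}$. Hence at most $\frac12+\log(s/y)/\log(1/\varepsilon)$ fine indices satisfy $Q_ky\le1$. The product of the remaining fine factors is bounded at height $y$. If $\varepsilon\le A^{-2}$, it follows that
$$|H'(x'+iy)|\le C|a|\,(s/y)^{1/2},\qquad x'\in I .$$
Thus the vertical segments from $I$ up to height $\varepsilon^{1/4}s$ have images of length at most $2C|a|s\,\varepsilon^{1/8}$. For small $\varepsilon$ we conclude that
$$|H(x+s)-H(x)|\ge|a|s/4,\qquad\operatorname{diam}H(I)\le C'|a|s. \tag{3.3}$$
So $\partial\Omega$ has bounded turning, and it is a quasicircle by Ahlfors' criterion.

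*Step 2: the dimension.* If the product is infinite, then $Q_{k+1}/Q_k\to\infty$. So in all cases the number of $k$ with $Q_k\le1/y$ is $o(\log(1/y))$ as $y\to0$. By (3.2), $|H'(x+iy)|\le y^{-o(1)}$. Hence $H$ is Hölder continuous with every exponent less than one, and $\partial\Omega$ has dimension one.

*Step 3: the length.* Let $\mu_k(y)$ be the mean of $|\theta_k|$ on the line $\operatorname{Im}u=y$. Parseval's formula for $\theta_k^{1/2}$ gives
$$1+\tau^2/4\le\mu_k(y)\le1+A\tau^2,\qquad\tau=|t_k|e^{-2\pi Q_ky}. \tag{3.4}$$
We claim that for $0<y\le s$,
$$\int_I|H'(x'+iy)|\,dx'\asymp|a|s\prod_{k\text{ fine}}\mu_k(y). \tag{3.5}$$

Put $\varepsilon_k=1/(Q_ks)$ for the first fine index, and $\varepsilon_k=Q_{k-1}/Q_k$ for the later ones. Then $\sum\varepsilon_k\le2\sqrt\varepsilon$. Fix a fine index $k$, and let $g$ be the product of the $|\theta_j(\cdot+iy)|$ over the fine $j<k$.

Cut $I$ into intervals of length $1/Q_k$ and a shorter remainder at the right end. By (3.2), $\log g$ oscillates by $O(\varepsilon_k)$ on each of these intervals. It has bounded oscillation on the last stretch of $I$ of length $1/(\varepsilon_kQ_k)$. So the remainder carries a fraction $O(\varepsilon_k)$ of $\int_Ig$. Therefore
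$$\int_Ig\,|\theta_k(\cdot+iy)|=\mu_k(y)\,(1+O(\varepsilon_k))\int_Ig .$$
For small $\varepsilon$, multiplying these relations proves (3.5).

Suppose that $\sum|t_k|^2<\infty$. By (3.4), the product in (3.5) is bounded independently of $I$ and $y$. Letting $y\to0$ and using (3.3), we see that the length of $H(I)$ is at most a constant times $|H(x+s)-H(x)|$. So $\partial\Omega$ is chord-arc.

Suppose that $\sum|t_k|^2=\infty$. By (3.4) and (3.5) with $I=[0,1]$, the integrals of $|H'|$ tend to infinity as $y\to0$. Then the derivative of the Riemann map of $\Omega$ is not in the Hardy space $H^1$. So $\partial\Omega$ is not rectifiable [Pom92, §6.3]. ∎

## 4. Siegel disks in the renormalisation tower

We recall what is needed from the near-parabolic renormalisation $\mathcal R$ of Inou and Shishikura [IS06]. We follow the presentation in [Che25], and use the numbering of its revised arXiv version.

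### 4.1. The changes of coordinates

The **mirror image** of a map $h$ is $z\mapsto\overline{h(\bar z)}$. Let $g_0$ be the mirror image of $P_\alpha$, linearly normalised to have critical value $-4/27$. Given $g_n$, let $f_n$ be whichever of $g_n$ and its mirror image has multiplier $e(\alpha_n)$, and put $g_{n+1}=\mathcal Rf_n$. This sequence is well defined [Che25, Proposition 6.1]. All these maps have critical value $-4/27$, and they are univalent on a fixed disk about $0$.

Put
$$\operatorname{Exp}(w)=-\tfrac4{27}e(w),\qquad\iota(w)=2-\bar w,\qquad\Pi=\{\tfrac12\le\operatorname{Re}w\le\tfrac32,\ \operatorname{Im}w\ge-2\}.$$
The reflection $\iota$ preserves $\Pi$ and lifts complex conjugation under $\operatorname{Exp}$.

Let $h=f_n$. Its Fatou coordinate $\Phi_h$ conjugates $h$ to the translation by $1$ and sends the critical value to $1$. It maps a petal conformally onto a strip $0<\operatorname{Re}w<1/\alpha_n-c_1$ containing the interior of $\Pi$. Using the dynamics, $\Phi_h^{-1}$ extends to the right, onto the set $\Pi_h$ of [Che25, §5.1]. Define
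$$\Upsilon_h=\operatorname{Exp}^{-1}\circ\,\Phi_h^{-1}:\Pi_h\to\mathbb C,\qquad\Upsilon_h(1)=1 .$$
Let $\Upsilon_n=\Upsilon_h$ if $f_n=g_n$, and $\Upsilon_n=\iota\circ\Upsilon_h$ otherwise. Thus $\Upsilon_n$ goes from the logarithmic plane of $g_{n+1}$ to that of $g_n$.

**Proposition 4.1** ([Che25, §5, Lemma 6.2, Proposition 6.3]; see also [Che19]). *There are absolute constants $C_1$, $\delta_1>0$ and $\delta_2<1$ such that the following hold for $h=f_n$.*

1. *$\Upsilon_h$ is univalent on $\Pi$ and maps it into $\Pi'=\{w\in\Pi: d(w,\partial\Pi)\ge\delta_1\}$. It contracts the hyperbolic metric of $\operatorname{int}\Pi$ by the factor $\delta_2$.*
2. *There are $\sigma\in\mathbb C$ with $\alpha_n/C_1\le|\sigma|\le C_1\alpha_n$, and a holomorphic map $L$ on $\Pi_h$, such that*
$$\operatorname{Exp}\circ\Upsilon_h=\frac{\sigma}{1-e(-\alpha_nL)} .$$
3. *$|L'(w)-1|\le C_1/\operatorname{Im}w$ for $\operatorname{Im}w\ge1$, and*
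$$|L(w)-w|\le C_1\min\{\log(1/\alpha_n),\ \log(2+|w|)\}.$$
*Moreover, $L(w)-w$ has a limit $\ell$ as $\operatorname{Im}w\to\infty$.*

Differentiating (2) gives
$$\Upsilon_h'=\frac{\alpha_nL'}{1-e(\alpha_nL)}. \tag{4.1}$$

**Lemma 4.2.** *There is an absolute constant $y_0$ such that $\Pi_h$ contains*
$$\Sigma_h=\{0\le\operatorname{Re}w\le1/\alpha_n+1,\ \operatorname{Im}w\ge y_0\}.$$
*On $\operatorname{Im}w\ge y_0-1$, the map $\mathcal Rh$ has a lift $T$ with $|T(w)-w+1/\alpha_n|\le1/10$. If $w$ and $T(w)$ both lie in $\Sigma_h$, then $\Upsilon_h(w)=\Upsilon_h(T(w))+1$.*

*Proof.* By the construction of $\mathcal Rh$, there is a set $X\subset\Pi_h$ which a lift $T$ of $\mathcal Rh$ maps onto $\Pi$. The set $\Pi_h$ consists of the part of the Fatou strip with $\operatorname{Im}w\geq -2$, together with translates $X,X-1,\dots,X-k$. The last of these lies in the Fatou strip. By [Che25, Propositions 7.1 and 7.2] and their proofs, $T(w)-w\to-1/\alpha_n$ at $i\infty$, and $\Upsilon_h=\Upsilon_h\circ T+1$ on the upper part of $X$.

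As $\mathcal Rh$ is univalent on a fixed disk, the Koebe theorem shows that above a fixed height $T$ is as close as we wish to the translation by $-1/\alpha_n$. There, $X$ is within $1/10$ of $\Pi+1/\alpha_n$. This gives $\Sigma_h\subset\Pi_h$. The functional relation extends by analytic continuation. ∎

### 4.2. Siegel disks and Green functions

Let $\Delta(g_n)$ be the Siegel disk of $g_n$, and let $W_n=\operatorname{Exp}^{-1}(\Delta(g_n)\setminus\{0\})$. This set lies in $\operatorname{Im}w>-2$. We use the following known facts.

**Proposition 4.3.**

1. *$\partial\Delta(g_n)$ is a Jordan curve. It contains the critical point if and only if $\alpha$ is a Herman number.*
2. *For $w\in\Pi_{f_n}$ in the Fatou strip, $w\in W_{n+1}$ if and only if $\Upsilon_n(w)\in W_n$.*

Part (1) is [Che25, Corollaries D and E], combined with the invariance of the Herman numbers under $\mathrm{PGL}(2,\mathbb Z)$. Part (2) says that renormalisation carries the Siegel disk to the Siegel disk, a fact which also underlies [CC15, SY]. It is contained in [Che25, §7.2 and Theorem 8.8]. There, a closed set $\mathcal M_{n-1}$ is identified with a fundamental piece of the lift of the union of $\Delta(g_n)$ and the post-critical set of $g_n$. This set is tiled by translates of $\Upsilon_n(\mathcal M_n)$, the last tile being incomplete.

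Let $H_n:\mathbb H\to W_n$ be the lifted Riemann map, with $H_n(u)-u\to ib_n$. It conjugates the lifts of $g_n$ to real translations. Let $\eta_n=\operatorname{Im}H_n^{-1}$ on $W_n$, and $\eta_n=0$ elsewhere. Up to a constant factor, this is the lifted Green function of $\Delta(g_n)$.

**Lemma 4.4.** *On $\overline{W_{n+1}}\cap\Pi_{f_n}$ we have $\eta_n\circ\Upsilon_n=\alpha_n\eta_{n+1}$. Moreover, $2\pi b_n=B_n+O(1)$, with an absolute constant.*

*Proof.* On the Fatou strip, $\eta_n\circ\Upsilon_n$ is $1$-periodic, harmonic in $W_{n+1}$, and zero outside $W_{n+1}$. By Proposition 4.1,
$$\operatorname{Im}\Upsilon_n(w)-\alpha_n\operatorname{Im}w\longrightarrow\tfrac1{2\pi}\log(1/\alpha_n)+O(1)\quad\text{as }\operatorname{Im}w\to\infty .$$
So $\eta_n\circ\Upsilon_n-\alpha_n\eta_{n+1}$ extends to a bounded periodic harmonic function on $W_{n+1}$ which vanishes on the boundary. It is therefore zero. The relation passes to the rest of $\overline{W_{n+1}}\cap\Pi_{f_n}$ by invariance under the dynamics.

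Comparing the constants at $i\infty$ gives
$$b_n=\alpha_nb_{n+1}+\tfrac1{2\pi}\log(1/\alpha_n)+O(1).$$
Since $b_m\ge-2$ for all $m$, iteration yields $2\pi b_n\ge B_n-O(1)$. The opposite inequality is Yoccoz's lower bound for the Siegel disk of a univalent map [Yoc95]. ∎

By Proposition 4.1(1), the composition
$$U_n=\Upsilon_0\circ\cdots\circ\Upsilon_{n-1}:\Pi\to\Pi$$
is conformal or anti-conformal, and it fixes $1$. A point $w\in\operatorname{int}\Pi$ lies in $W_n$ exactly when $U_n(w)\in W_0$. The map $H_0^{-1}\circ U_n\circ H_n$ multiplies imaginary parts by $\beta_{n-1}$. Hence, on each component of $H_n^{-1}(W_n\cap\operatorname{int}\Pi)$,
$$H_0^{-1}\circ U_n\circ H_n\ \text{ is a similarity of ratio }\beta_{n-1}\text{ preserving }\mathbb H. \tag{4.2}$$

## 5. Comparing the linearisations with the model

**Theorem 5.1.** *Assume that $\alpha$ has unbounded type and $\delta=\inf D_n>0$. Put $\rho=e^{-\delta/2}$. There is $M$ such that for every $\varepsilon>0$ and all sufficiently large $n$:*

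1. *$|H_n(u)-u-ib_n|\le M$ on $\mathbb H$;*
2. *there is a $(\rho,\varepsilon)$-model product $\Theta_n$ with $|H_n'/\Theta_n-1|\le\varepsilon$ on $\mathbb H$.*

*The factors of $\Theta_n$ are indexed by the resonant levels $m\ge n$. The factor of level $m$ has frequency $q_{n,m}$, and its coefficient has modulus $(1+o(1))e^{-D_m}$ as $m\to\infty$.*

*Proof.* Put $M=1+2C_1+\log\frac1{1-\rho}$. Implicit constants may depend on $\delta$. By Lemmas 2.1 and 4.4, for all large $n$ we have
$$b_{n+1}-M-C_1\log(1/\alpha_n)\ge B_{n+1}/(4\pi)\ge y_0+1. \tag{5.1}$$
We only consider such $n$.

Write $h=f_n$ and $K=H_{n+1}$. Let $H$ be the lifted Riemann map for $f_n$, so that $H=H_n$ or $H=\iota\circ H_n\circ\iota$. In Steps 1, 2 and 4 we fix $y>0$ and assume that
$$|K(u)-u-ib_{n+1}|\le M\quad\text{for }\operatorname{Im}u>y. \tag{5.2}$$
By (3.1), this holds when $y$ exceeds an absolute constant.

*Step 1: the relation between two levels.* For $\operatorname{Im}u>y$, the point $K(u)$ lies above height $y_0+1$, and $T(K(u))=K(u-1/\alpha_n)$. By Lemma 4.2, the real parts of the points $K(u+k/\alpha_n)$, $k\in\mathbb Z$, increase in steps of at most $1/\alpha_n+1/10$. So one of these points lies in the interior of $\Sigma_h$. Define
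$$\hat H(u)=\Upsilon_h\big(K(u+k/\alpha_n)\big)-k$$
for any such $k$. By Lemma 4.2, this does not depend on the choice of $k$. Thus $\hat H$ is holomorphic on $\operatorname{Im}u>y$.

By Lemma 4.4, $H^{-1}\circ\hat H$ has imaginary part $\alpha_n\operatorname{Im}u$. Hence it equals $\alpha_nu+x_n$, for a real constant $x_n$ independent of $y$. Consequently, every point above height $\alpha_ny$ is congruent modulo $1$ to a point $v$ with
$$v=\alpha_nu+x_n,\qquad w:=K(u)\in\Sigma_h,\qquad H(v)=\Upsilon_h(w). \tag{5.3}$$
By (5.2), such a point satisfies $|\operatorname{Re}v-x_n|\le M+2$.

*Step 2: proof of (1).* For points as in (5.3), put
$$Z=e(\alpha_nL(w)),\qquad\zeta=L(w)-u-ib_{n+1}-\ell,\qquad t_n=e\big(\alpha_n(ib_{n+1}+\ell)-x_n\big).$$
Then
$$Z=t_n\,e(v)\,e(\alpha_n\zeta),\qquad|\zeta|\le M+2C_1\log(1/\alpha_n). \tag{5.4}$$
By (5.1) and Lemma 4.4,
$$|Z|,\ |t_n|\le e^{-D_n/2}\le\rho,\qquad|t_n|=\exp\big(-D_n+O(\alpha_n\log(1/\alpha_n))\big). \tag{5.5}$$

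The bound on $Z$ holds on the whole connected set $\Sigma_h\cap\{\operatorname{Im}w\ge b_{n+1}-M\}$. On this set, Proposition 4.1(2) gives
$$\Upsilon_h=\alpha_nL-\tfrac1{2\pi i}\log(1-Z)+\text{const}.$$
Both $\zeta$ and $Z$ tend to zero at $i\infty$, which determines the constant:
$$H(v)-v-ib_n=\alpha_n\zeta-\tfrac1{2\pi i}\log(1-Z).$$
The right-hand side has modulus at most $M/4+C_1+\frac1{2\pi}\log\frac1{1-\rho}\le M$.

Thus the bound (5.2) on level $n+1$ above height $y$ implies the same bound on level $n$ above height $\alpha_ny$. Start from a deep level, where (3.1) applies above a fixed height, and let that level tend to infinity. This proves (1) for all large $n$. From now on, (5.2) holds for every $y>0$.

*Step 3: the products.* For a resonant level $m\ge n$, define $t_{n,m}$ by downward induction on $n$. Put
$$t'_{m,m}=t_m,\qquad t'_{n,m}=t_{n+1,m}\,e(-q_{n,m}x_n)\quad(n<m).$$
Let $t_{n,m}=t'_{n,m}$ if $f_n=g_n$, and $t_{n,m}=\overline{t'_{n,m}}$ otherwise.

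Let $\Theta_n$ be the product with frequencies $q_{n,m}$ and coefficients $t_{n,m}$. Let $\widetilde\Theta_n$ be the product with the same frequencies and coefficients $t'_{n,m}$. Conjugating $H$ by $\iota$ corresponds to conjugating the coefficients. So $|H_n'/\Theta_n-1|$ and $|H'/\widetilde\Theta_n-1|$ have the same supremum on each horizontal line.

We have $|t_{n,m}|=|t_m|\le\rho$. By (5.5), $|t_m|=(1+o(1))e^{-D_m}$ along the resonant levels. For resonant $m<m'$, Lemma 2.2 gives $q_{n,m}/q_{n,m'}\le4\alpha_m$. By Lemma 2.1, $\Theta_n$ is therefore a $(\rho,\varepsilon)$-model product when $n$ is large.

*Step 4: proof of (2).* Differentiating (5.3) and using (4.1), we obtain
$$H'(v)=K'(u)\,\frac{L'(w)}{1-Z}. \tag{5.6}$$
Here $L'(w)=1+O(1/B_{n+1})$.

If $n$ is not resonant, then $1/(1-Z)=1+O(e^{-D_n/2})$ by (5.5). If $n$ is resonant, then (5.4) and (5.5) give
$$\frac1{1-Z}=\frac{1+O(\alpha_n\log(1/\alpha_n))}{1-t_n\,e(v)} .$$

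It remains to compare the factors from resonant levels $m>n$. By Lemma 2.2,
$$q_{n+1,m}u=(q_{n,m}+r)(v-x_n),\qquad|r|=\alpha_{n+1}\cdots\alpha_m\le1/4 .$$
Since $|\operatorname{Re}v-x_n|\le M+2$,
$$\big|t_{n+1,m}e(q_{n+1,m}u)-t'_{n,m}e(q_{n,m}v)\big|\le2\pi|r|\,|v-x_n|\,e^{-2\pi(q_{n,m}-1/4)\operatorname{Im}v}=O(|r|).$$
Both terms on the left have modulus at most $\rho$. So the corresponding factors have ratio $1+O(|r|)$.

Inserting these estimates in (5.6) gives
$$\frac{H'(v)}{\widetilde\Theta_n(v)}=\frac{K'(u)}{\Theta_{n+1}(u)}\,(1+O(E_n)),$$
where
$$E_n=\frac1{B_{n+1}}+\sum_{m>n\text{ resonant}}\alpha_{n+1}\cdots\alpha_m+\begin{cases}\alpha_n\log(1/\alpha_n)&n\text{ resonant},\\ e^{-D_n/2}&\text{otherwise}.\end{cases}$$
The series $\sum E_n$ converges, by Lemma 2.1 and the bound $\alpha_{n+1}\cdots\alpha_m\le4^{\,n+1-m}\alpha_m$.

Let $R_n(y)$ be the supremum of $|H_n'/\Theta_n-1|$ above height $y$. We have shown that
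$$1+R_n(\alpha_ny)\le(1+CE_n)\,(1+R_{n+1}(y)).$$
By (3.1) and (3.2), $R_m(y)\to0$ as $y\to\infty$, uniformly in $m$. Iterating the inequality gives
$$R_n(y)\le\prod_{j\ge n}(1+CE_j)-1\qquad\text{for all }y>0 .$$
The right-hand side tends to zero as $n\to\infty$. ∎

## 6. Distortion of the changes of coordinates

### 6.1. Failure of the John condition

**Lemma 6.1.** *Let $\gamma_n\subset\Pi'$ be curves of bounded length, defined along a sequence $n\to\infty$. Assume that $\min_{\gamma_n}\operatorname{Im}w\to\infty$. Then the oscillation of $\log|U_n'|$ on $\gamma_n$ tends to zero.*

*Proof.* Let $\gamma_n^k$ be the image of $\gamma_n$ under $\Upsilon_{n-k}\circ\cdots\circ\Upsilon_{n-1}$. It lies in $\Pi'$, where the Euclidean metric is comparable to the hyperbolic metric of $\operatorname{int}\Pi$. So $\gamma_n^k$ has length $O(\delta_2^k)$. By the Koebe theorem, the functions $\log|\Upsilon_j'|$ have uniformly bounded gradients on $\Pi'$. Hence the curves with $k\ge k_0$ contribute $O(\delta_2^{k_0})$ to the oscillation.

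It remains to treat each fixed $k$. Let $w\in\Pi'$ have large imaginary part. Then $\operatorname{Im}L(w)\ge\operatorname{Im}w/2$, and $|L''(w)|=O(1/\operatorname{Im}w)$ by Cauchy's estimate. Also
$$\frac{\alpha_j}{|1-e(-\alpha_jL(w))|}\le\frac1{2\pi\operatorname{Im}L(w)} .$$
By Proposition 4.1(2) and (4.1), both $|\operatorname{Exp}\Upsilon_j(w)|$ and the gradient of $\log|\Upsilon_j'|$ at $w$ are $O(1/\operatorname{Im}w)$, uniformly in $j$. The first bound shows, by induction on $k$, that the height of $\gamma_n^k$ tends to infinity with $n$. The second shows that its contribution tends to zero. ∎

**Proposition 6.2.** *If $\inf D_n=0$, then $\Delta_\alpha$ is not a John domain.*

*Proof.* Suppose that it is. The characterisation of John domains in [Pom92, Theorem 5.2], written in the coordinate $u$, provides $C$ and $\kappa>0$ with
$$|H_0'(x+iy_1)|\le C\,(y_2/y_1)^{1-\kappa}\,|H_0'(x+iy_2)|,\qquad0<y_1\le y_2\le1. \tag{6.1}$$
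Fix $\Lambda>1$. Let $n\to\infty$ along a sequence with $D_n\to0$. Then $\alpha_n\to0$, because $B_{n+1}\ge1$. By Lemma 4.4, $b_{n+1}=o(1/\alpha_n)$.

Consider the vertical segment from $w_1=1+i/(\Lambda\alpha_n)$ to $w_2=1+i/\alpha_n$. By (3.1), it lies in $W_{n+1}$, and on it
$$H_{n+1}^{-1}(w)=w-ib_{n+1}+o(1),\qquad(H_{n+1}^{-1})'(w)=1+o(1).$$
Put $v_j=H_0^{-1}(U_{n+1}(w_j))$ for $j=1,2$. By (4.2),
$$\operatorname{Im}v_2\to0,\qquad\frac{\operatorname{Im}v_2}{\operatorname{Im}v_1}\to\Lambda,\qquad\operatorname{Re}(v_2-v_1)=o(\operatorname{Im}v_1).$$

On the segment, $L'=1+o(1)$ and $\alpha_nL(w)=i\alpha_n\operatorname{Im}w+o(1)$. So (4.1) gives
$$\frac{|\Upsilon_n'(w_1)|}{|\Upsilon_n'(w_2)|}\to\frac{1-e^{-2\pi}}{1-e^{-2\pi/\Lambda}}\ge\frac\Lambda7 .$$
It also shows that the image $\gamma_n$ of the segment under $\Upsilon_n$ has length $O(\Lambda)$. As in the proof of Lemma 6.1, the height of $\gamma_n$ tends to infinity. That lemma and the chain rule now give
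$$\liminf\,|H_0'(v_1)|/|H_0'(v_2)|\ge\Lambda/7 .$$
By the Koebe theorem, the horizontal offset between $v_1$ and $v_2$ is negligible. Hence (6.1) yields $\Lambda/7\le C\Lambda^{1-\kappa}$. This is false for large $\Lambda$. ∎

### 6.2. Modulus of continuity for Herman numbers

**Proposition 6.3.** *Let $\alpha$ be a Herman number. There are $C$ and $c,\lambda\in(0,1)$ such that for every $n\ge1$:*

1. *there are $x,x'\in\mathbb R$ with $|x-x'|\le\beta_{n-1}$ and $|H_0(x)-H_0(x')|\ge c^{\,n+1}$;*
2. *$\operatorname{Im}u\cdot|H_0'(u)|\le C\lambda^n$ whenever $0<\operatorname{Im}u\le\beta_{n-1}$.*

*Proof.* (1) Choose an absolute constant $y_1$ so large that $|L'|\ge1/2$ and $\operatorname{Im}L\ge0$ at $1+iy_1$. At this point (4.1) gives $|\Upsilon_j'|\ge1/(4\pi|L|)$, which is bounded below. By the Koebe theorem on $\Pi$, the numbers $|\Upsilon_j'(1)|$ are bounded below uniformly in $j$. So for a suitable $c$,
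$$|U_n(w)-1|\ge c^{\,n+1}\quad\text{when }|w-1|=1/4 .$$

By Proposition 4.3(1), the critical value of $g_n$ lies on $\partial\Delta(g_n)$. Thus $1=H_n(x_0)$ and $2=H_n(x_0+1)$ for some real $x_0$. Let $x_1\in(x_0,x_0+1)$ be the first parameter with $|H_n(x_1)-1|=1/4$. The arc $H_n([x_0,x_1])$ lies in $\operatorname{int}\Pi$. By (4.2), its image under $U_n$ is the image under $H_0$ of an interval of length at most $\beta_{n-1}$. The endpoints of that interval are the required points.

(2) We use the trajectories of [Che25, §7.4]. Since $\alpha$ is a Herman number, the set $\mathcal M_j$ lies in $\overline{W_{j+1}}$. The point $z_0=H_0(u)$ has a trajectory
$$z_{j+1}\in\mathcal M_j,\qquad z_j-\Upsilon_j(z_{j+1})\in\mathbb Z\qquad(j\ge0).$$
By Lemma 4.4, $\eta_j(z_j)=\operatorname{Im}u/\beta_{j-1}>0$, so $z_j\in W_j$.

By [Che25, Lemma 7.6 and Proposition 7.7], there are absolute constants $\delta_3>0$ and $\lambda<1$, and open sets containing the $\delta_3$-neighbourhoods of the sets $\mathcal M_j$, with the following property. Their hyperbolic densities $\varrho_j$ satisfy
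$$\varrho_{j-1}(z_j)\,|\Upsilon_j'(z_{j+1})|\le\lambda\,\varrho_j(z_{j+1}),\qquad j\ge1 .$$
We have $\varrho_j\le2/\delta_3$ on $\mathcal M_j$. The density $\varrho_0$ is bounded below, since its domain lies in a vertical strip. Also $|\Upsilon_0'(z_1)|$ is bounded, since $z_1$ ranges over a compact set. Therefore
$$\prod_{j<n}|\Upsilon_j'(z_{j+1})|\le C\lambda^n .$$

On $W_j$ put $d_j=\eta_j/|\nabla\eta_j|$, so that $d_j(H_j(u))=\operatorname{Im}u\cdot|H_j'(u)|$. Lemma 4.4 gives
$$d_j(z_j)=|\Upsilon_j'(z_{j+1})|\,d_{j+1}(z_{j+1}).$$
It remains to bound $d_n(z_n)$, given that $\eta_n(z_n)\le1$.

Suppose that $W_n$ contains the disk of radius $R>2$ about $z_n$. Being periodic and simply connected, it then contains the half-plane $\operatorname{Im}z>\operatorname{Im}z_n-R+1$. This forces $\eta_n(z_n)\ge R-1>1$, which is impossible. So $d(z_n,\partial W_n)\le2$, and $d_n(z_n)\le4$ by the Koebe theorem. ∎

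## 7. Proofs of the main theorems

Recall that $\Delta(g_0)$ is similar to the mirror image of $\Delta_\alpha$.

*Proof of Theorems A and B.* Every quasidisk is a John domain. By Proposition 6.2, the John property implies $\inf D_n>0$. It remains to assume $\inf D_n>0$, and to prove that $\Delta_\alpha$ is a quasidisk with the properties listed in Theorem B.

If $\alpha$ has bounded type, this follows from [Dou87, Swi98, GJ02]. In this case $\sum e^{-2D_n}=\infty$.

Let $\alpha$ have unbounded type. Take $\rho$ from Theorem 5.1, and then $\varepsilon$ from Proposition 3.2. Choose $n$ so large that Theorem 5.1 applies and $b_n>M$. By Lemma 2.1, the non-resonant levels contribute a finite amount to $\sum e^{-2D_m}$. So the coefficients of $\Theta_n$ are square summable exactly when that series converges. By Proposition 3.2, $\partial\Delta(g_n)$ is a quasicircle of dimension one. It is chord-arc if the series converges, and it has infinite length otherwise.

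By Theorem 5.1(1), the curve $\partial W_n$ lies in $\operatorname{Im}w>0$. So it avoids $1$, and $\partial\Delta(g_n)$ avoids the critical value. By Proposition 4.3(1), $\alpha$ is not a Herman number, and neither $\partial\Delta(g_n)$ nor $\partial\Delta(g_0)$ contains a critical point.

On each of these two curves, the dynamics is therefore a bi-Lipschitz homeomorphism conjugate to an irrational rotation. The interiors of finitely many iterates of any subarc cover the curve. It follows that each of the following properties holds for the whole curve if and only if it holds for any one subarc: bounded turning, dimension one, the chord-arc condition, and infinite length.

The periodic curve $\partial W_n$ crosses $\operatorname{int}\Pi$. The map $U_n$ sends a closed subarc of $\partial W_n\cap\operatorname{int}\Pi$ to a subarc of $\partial W_0$, and it is bi-Lipschitz there. So all four properties pass from $\partial\Delta(g_n)$ to $\partial\Delta(g_0)$. This proves Theorem A and the three cases of Theorem B.

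For the last assertion of Theorem B, note that a chord-arc curve is a rectifiable quasicircle, so it can only occur in case (3). Conversely, $\sum e^{-2D_n}<\infty$ implies $\inf D_n>0$. ∎

*Proof of Theorem C.* The condition $\log(a_0\cdots a_n)=O(n)$ is equivalent to $\log(1/\beta_n)=O(n)$.

If $\Delta_\alpha$ is a Hölder domain, then $H_0$ is Hölder continuous on $\mathbb R$, with some exponent $\gamma>0$. Proposition 6.3(1) gives $c^{\,n+1}=O(\beta_{n-1}^\gamma)$. Hence $\log(1/\beta_n)=O(n)$.

Conversely, suppose that $\beta_n\ge e^{-C'n}$ for $n\ge1$, and put $\gamma=\min\{1/2,\ \log(1/\lambda)/C'\}$. For $\beta_n<\operatorname{Im}u\le\beta_{n-1}$, Proposition 6.3(2) gives
$$\operatorname{Im}u\cdot|H_0'(u)|\le C\lambda^n\le C\beta_n^\gamma\le C(\operatorname{Im}u)^\gamma .$$
Integrating along vertical and horizontal segments shows that $H_0$ is Hölder continuous with exponent $\gamma$ near $\mathbb R$. So $\Delta_\alpha$ is a Hölder domain. ∎

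## References

[ABC04] A. Avila, X. Buff, A. Chéritat, *Siegel disks with smooth boundaries*, Acta Math. 193 (2004).

[BC03] X. Buff, A. Chéritat, *Quadratic Siegel disks with rough boundaries*, arXiv:math/0309067.

[BC06] X. Buff, A. Chéritat, *The Brjuno function continuously estimates the size of quadratic Siegel disks*, Ann. of Math. 164 (2006).

[BC07] X. Buff, A. Chéritat, *How regular can the boundary of a quadratic Siegel disk be?*, Proc. Amer. Math. Soc. 135 (2007).

[Car92] L. Carleson, *Geometry of Julia sets*, in *Problems in holomorphic dynamics*, arXiv:math/9205209.

[CC15] D. Cheraghi, A. Chéritat, *A proof of the Marmi–Moussa–Yoccoz conjecture for rotation numbers of high type*, Invent. Math. 202 (2015).

[Che19] D. Cheraghi, *Typical orbits of quadratic polynomials with a neutral fixed point: non-Brjuno type*, Ann. Sci. Éc. Norm. Supér. 52 (2019).

[Che23] D. Cheraghi, *Arithmetic geometric model for the renormalisation of irrationally indifferent attractors*, Nonlinearity 36 (2023).

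[Che25] D. Cheraghi, *Topology of irrationally indifferent attractors*, arXiv:1706.02678.

[DL22] D. Dudko, M. Lyubich, *Uniform a priori bounds for neutral renormalization*, arXiv:2210.09280.

[DLL26] D. Dudko, W. R. Lim, M. Lyubich, *Rigidity of the attractor of neutral renormalization*, arXiv:2609.37383.

[Dou87] A. Douady, *Disques de Siegel et anneaux de Herman*, Astérisque 152–153 (1987).

[GJ02] J. Graczyk, P. Jones, *Dimension of the boundary of quasiconformal Siegel disks*, Invent. Math. 148 (2002).

[Her86] M. Herman, *Conjugaison quasi symétrique des difféomorphismes du cercle à des rotations et applications aux disques singuliers de Siegel*, manuscript, 1986.

[IS06] H. Inou, M. Shishikura, *The renormalization for parabolic fixed points and their perturbation*, preprint, 2006.

[Lim26] W. R. Lim, *Lebesgue measure of the postcritical set of neutral quadratic polynomials*, arXiv:2609.35563.

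[Pet04] C. L. Petersen, *On holomorphic critical quasi-circle maps*, Ergodic Theory Dynam. Systems 24 (2004).

[Pom92] Ch. Pommerenke, *Boundary behaviour of conformal maps*, Springer, 1992.

[PZ04] C. L. Petersen, S. Zakeri, *On the Julia set of a typical quadratic polynomial with a Siegel disk*, Ann. of Math. 159 (2004).

[Swi98] G. Świątek, *On critical circle homeomorphisms*, Bol. Soc. Brasil. Mat. 29 (1998).

[SY] M. Shishikura, F. Yang, *The high type quadratic Siegel disks are Jordan domains*, arXiv:1608.04106.

[Yoc95] J.-C. Yoccoz, *Théorème de Siegel, nombres de Bruno et polynômes quadratiques*, Astérisque 231 (1995).
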